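# The existence of dilogarithm identities in cluster algebras is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every period of a seed in a cluster algebra yields a dilogarithm identity. We prove that no algorithm decides whether a skew symmetric exchange matrix has a period whose identity is nontrivial. This follows from a general theorem: for every quiver $R$ with at least one arrow, it is undecidable whether $R$ occurs as a full subquiver in the mutation class of a given quiver. Both results hold for quivers with a fixed number of vertices and no frozen vertices.

## 1. Introduction

Cluster algebras [FZ1] are built by iterating one operation, the mutation of seeds. A sequence of mutations may bring a seed back to itself, and it is then called a *period*. Periods are the common source of the periodic Y-systems of two-dimensional integrable models and of the dilogarithm identities attached to them. Nakanishi [Na] proved that every period of a seed with skew symmetric exchange matrix yields an identity for the Rogers dilogarithm. The pentagon identity comes from the quiver with two vertices and one arrow.

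In this paper we ask which exchange matrices carry such an identity, apart from sums of copies of Euler's identity $L(x)+L(1-x)=\pi^2/6$.

We first recall the background. The classification of periods was proposed at the end of [Na, Section 3]. Periodic Y-systems have since been classified in special families, for example bipartite recurrent quivers [GP] and systems of rank two [Miz]. In the opposite direction, Fomin and Neville [FN, Theorem 9.1] showed that a mutation cycle is never a period if all its quivers have at least two arrows between every pair of vertices. The difficulty is that small multiplicities may first appear very far from the initial quiver.

Fomin asked whether one can decide if a mutation class contains a quiver with exactly $k$ arrows between two vertices. Soukup [So] proved that this problem is NP-hard when frozen vertices are allowed. Some other properties of mutation classes are decidable in small rank; see [AHJL] for a recent example.

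We now describe our results. Fix a quiver $R$ with at least one arrow, an integer $T\ge2$, and a finitely presented group $\Gamma$. From a word $\mathsf w$ in the generators of $\Gamma$ we compute a quiver $B_{\mathsf w}$, on a vertex set independent of $\mathsf w$, with the following properties (Theorem 5.1).

- If $\mathsf w=1$ in $\Gamma$, then $R$ is a full subquiver of a quiver in the mutation class of $B_{\mathsf w}$.
- If $\mathsf w\ne1$, then every nonzero arrow multiplicity in the whole mutation class is at least $T$.

Hence the occurrence of any prescribed $R$ is undecidable, and Fomin's question has a negative answer for every $k\ge1$. We also show that a seed has a nontrivial dilogarithm identity exactly when a single arrow occurs in its mutation class (Theorem 2.3). So there is no effective classification of the exchange matrices that carry dilogarithm identities.

The main work lies in the case $\mathsf w\neq 1$, where every sequence of mutations has to be controlled. For this we prove a ping-pong theorem in which whole subquivers, with arbitrary internal structure, take the place of single vertices (Theorem 3.2). It is inspired by Warkentin's forks [Wa] and the exits of [FN]. Theorem 3.4 is a variant of the fork lemma that allows nonadjacent vertices; compare [Er].

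Three further ideas come from earlier work. We use Mihailova's subgroup of a direct product [Mih]. We realize reflections by sequences of mutations, as was done for Weyl groups in [IIO]. We also subdivide arrows, in the spirit of [FIL].

The paper is arranged as follows. Section 2 relates dilogarithm identities to single arrows. Section 3 gives two criteria that keep multiplicities large. Section 4 constructs the quivers $B_{\mathsf w}$. Section 5 states and proves the main theorem.

## 2. Periods of seeds and dilogarithm identities

### 2.1. Quivers and mutations

We identify a skew symmetric integer matrix $B=(b_{vw})_{v,w\in V}$ with a quiver, and write $v\to w$ if $b_{vw}>0$. Two vertices are *adjacent* if $b_{vw}\ne0$, and are joined by a *single arrow* if $b_{vw}=\pm1$. A *subquiver* always means a full subquiver $B|_Y$. A vertex $k$ *separates* $v$ and $w$ if $v\to k\to w$ or $w\to k\to v$. We put $[x]_+=\max(x,0)$.

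The mutation $\mu_k$ changes the signs in row and column $k$. For each path $v\to k\to w$, it also adds $b_{vk}b_{kw}$ to $b_{vw}=-b_{wv}$. It commutes with restriction to any subset containing $k$. For a sequence $\mathbf k=(k_1,\dots,k_\ell)$ we put $\mu_{\mathbf k}=\mu_{k_\ell}\cdots\mu_{k_1}$. The quivers $\mu_{\mathbf k}(B)$ form the *mutation class* of $B$.

Seeds $(B,x,y)$, with coefficients in the universal semifield, are as in [FZ4, Na]. When all coefficients are set to 1 in the trivial semifield, the exchange relation reads
$$x_kx_k'=\prod_v x_v^{[b_{vk}]_+}+\prod_v x_v^{[-b_{vk}]_+}.\tag{2.1}$$
If $b_{kl}=0$, then $\mu_k$ and $\mu_l$ commute on seeds, and $\mu_l$ changes neither row $k$ nor $y_k$. For a set $K$ of pairwise nonadjacent vertices, $\mu_K$ denotes the product of the mutations at its elements.

Add to $B$ a frozen vertex $w^-$ and an arrow $w^-\to w$ for each $w\in V$. After applying $\mu_{\mathbf k}$, the entries $(w^-,v)$, $w\in V$, form the *$c$-vector* $c_v\in\mathbb Z^V$. Initially $c_v$ is the unit vector $e_v$.

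**Theorem 2.1** ([DWZ], [FZ4, Proposition 5.6], [NZ]). *Let $B'=\mu_{\mathbf k}(B)$. The $c$-vectors form a basis of $\mathbb Z^V$, each of them is either nonnegative or nonpositive, and*
$$b'_{vw}=c_v^{T}Bc_w.\tag{2.2}$$
*If $\varepsilon$ is the sign of $c_k$, a further mutation at $k$ replaces $c_k$ by $-c_k$, and $c_v$ by $c_v+[\varepsilon b'_{kv}]_+c_k$ for $v\neq k$.*

### 2.2. Periods and reduced sequences

A sequence $\mathbf k$ is a *period* if $\mu_{\mathbf k}(B,x,y)=(B,x,y)$. Let $y^{(p)}$ be the coefficient at $k_p$ just before the $p$th mutation. Let $N_+$ and $N_-$ count the indices $p$ at which the corresponding $c$-vector is positive and negative, respectively. By [Na, Theorem 6.1], for every period and all positive real values of the initial coefficients,
$$\frac6{\pi^2}\sum_{p=1}^{\ell}L\!\left(\frac{y^{(p)}}{1+y^{(p)}}\right)=N_-,\tag{2.3}$$
where $L$ is the Rogers dilogarithm. We call (2.3) *trivial* if the $y^{(p)}$ can be grouped into pairs of mutually inverse elements. It is then a sum of Euler identities, and $N_+=N_-$.

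A sequence is *reduced* if, between any two consecutive occurrences of a vertex $k$, there is a mutation at a vertex adjacent to $k$ at that moment. If this fails for two occurrences, we can commute them together and delete both. The final seed is unchanged, two mutually inverse $y^{(p)}$ disappear, and the other $y^{(p)}$ stay the same. In particular, every quiver in the mutation class is reached by a reduced sequence. Any consecutive part of a reduced sequence is reduced.

**Lemma 2.2.** *Let $\mathbf k$ be a reduced sequence in $Y\subset V$. Suppose that no quiver met along $\mathbf k$ has a single arrow between two vertices of $Y$. Start from real values $x_a=1$ for $a\in Y$ and $x_v\ge1$ for $v\notin Y$, and apply (2.1). Then each mutation strictly increases the value that it replaces.*

*Proof.* We use induction along the sequence, so all current values are at least 1. If $k$ is mutated for the first time, then $x_k'\ge2>x_k$.

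Otherwise, since the previous mutation at $k$, there has been a mutation at a neighbor of $k$. Let the last such mutation be at $j$, replacing $x_j^{\rm old}$ by $x_j$. Then $x_jx_j^{\rm old}>x_k^2$ and $x_j>x_j^{\rm old}$, so $x_j>x_k$. The later mutations changed neither row $k$ nor $x_j$. Hence $x_kx_k'>x_j^2>x_k^2$. ∎

### 2.3. Criterion for the existence of identities

The next theorem extends [FN, Theorem 9.1] to quivers with nonadjacent vertices. The vertices of the exchange graph are seeds up to relabeling.

**Theorem 2.3.** *The following conditions on $B$ are equivalent.*

(a) *Some quiver in the mutation class of $B$ has a single arrow.*

(b) *The seed $(B,x,y)$ has a nonempty reduced period.*

(c) *It has a period whose dilogarithm identity is nontrivial.*

(d) *It has a period with $N_+\ne N_-$.*

(e) *The exchange graph has a cycle of odd length.*

*Proof.* Assume (a), say $b'_{ij}=-1$ in $B'=\mu_{\mathbf k}(B)$, where $\mathbf k$ has length $\ell$. The pentagon relation gives (e). The alternating sequence $(i,j,\dots,i,j)$ of length ten is a period of the mutated seed, by type $A_2$ periodicity and [Na, Theorem 4.3]. Its coefficients are, twice over,
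$$y_i',\qquad y_j'(1+y_i'),\qquad \frac{1+y_j'+y_i'y_j'}{y_i'},\qquad \frac{1+y_j'}{y_i'y_j'},\qquad \frac1{y_j'},$$
so its normalized dilogarithm sum (2.3) is 6. Precede it by $\mathbf k$ and follow it by the reverse of $\mathbf k$. This gives a period of the initial seed with $N_-=\ell+6$ and $N_+=\ell+4$, which proves (d).

Clearly (d) implies (c). Deleting pairs as in Section 2.2 shows that (c) implies (b).

Finally, each of (b) and (e) gives a nonempty reduced sequence that returns the cluster to itself up to a permutation. For (e), this holds because deleting pairs preserves the parity of the length. If (a) fails, Lemma 2.2 with $Y=V$ excludes such a sequence. ∎

## 3. Exits

Fix an integer $T\ge2$. A quiver is *heavy* if all its nonzero entries have absolute value at least $T$. It is *totally heavy* if every quiver in its mutation class is heavy. A subquiver of a totally heavy quiver is totally heavy.

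We call $Y\subset V$ an *exit* of $B$ if $\mu_{\mathbf k}(B)$ is heavy for every reduced sequence $\mathbf k$ whose first vertex lies in $Y$. A heavy quiver whose vertex set is covered by exits is totally heavy.

### 3.1. Strong subsets

**Definition 3.1.** A nonempty subset $Y\subset V$ is *strong* in $B$ if the following hold.

(S1) There is a decomposition $V\setminus Y=I\sqcup O$ with $i\to a$ and $a\to o$ for all $i\in I$, $a\in Y$, $o\in O$. Either of $I$, $O$ may be empty.

(S2) There are real numbers $m_v\ge T$ $(v\in V)$ such that
$$|b_{vw}|\le\tfrac12m_vm_w\quad(v,w\in V),\qquad |b_{av}|\ge m_a+m_v\quad(a\in Y,\ v\notin Y).$$

**Theorem 3.2.** *If $Y$ is strong and $B|_Y$, $B|_I$, $B|_O$ are totally heavy, then $Y$ is an exit.*

We begin with the effect of mutations inside $Y$.

**Lemma 3.3.** *Under these assumptions, let $\mathbf k$ be a nonempty reduced sequence in $Y$, and put $B'=\mu_{\mathbf k}(B)$. Then $B'|_I=B|_I$. If $I\ne\emptyset$, then $I$ is strong in $B'$. The same statements hold for $O$.*

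*Proof.* Replacing $B$ by $-B$ exchanges $I$ and $O$, so it suffices to treat $I$. We first show that the $c$-vectors satisfy
$$c_a\in\mathbb Z^Y\ \ (a\in Y),\qquad c_i=e_i\ \ (i\in I),\qquad c_o=e_o+\phi\ \ (o\in O),\tag{3.1}$$
where $\phi\in\mathbb Z_{\ge0}^Y$ depends on $o$ and satisfies
$$\sum_{a\in Y}\phi_a\ge\min_{a\in Y}b_{ao}.\tag{3.2}$$

The first two assertions follow by induction from Theorem 2.1. Indeed, by (2.2), the current entry $(k,i)$ equals $-\sum_a(c_k)_ab_{ia}$. Its sign is opposite to that of $c_k$, so $c_i$ never changes.

For the third, let $\hat B$ be obtained from $B|_Y$ by adding vertices and arrows $a^-\to a\to a^+$ for each $a\in Y$. Let $\Phi_{ab}$ be the entry $(a^-,b^+)$ of $\mu_{\mathbf k}(\hat B)$. Column $b$ of $\Phi$ is the $Y$-part of the $c$-vector of $b^+$ for the quiver $\hat B|_{Y\cup\{b^+\}}$. That $c$-vector has $b^+$-coordinate 1, so $\Phi\ge0$ by Theorem 2.1.

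At each step, the entries $(k,b^+)$, $b\in Y$, form a $c$-vector for $-B|_Y$, so they have a common sign. Mutation at $k$ therefore acts linearly on nonnegative combinations of the columns $b^+$. It follows that $\phi=\Phi\,(b_{ao})_{a\in Y}$. So (3.2) holds provided $\Phi\ne0$.

To prove this, give $x_a$ degree 0 and $x_{a^\pm}$ degree 1. The degree vector lies in the kernel of $\hat B$. This property is preserved by mutation and makes every relation (2.1) homogeneous. Let $\delta\in\mathbb Z^Y$ be the vector of final degrees. By sign coherence, no arrows arise among the vertices $a^-$. The rows $a^-$ of the kernel equation thus read
$$\sum_{b\in Y}\delta_bc_b+\Phi\mathbf 1=0,$$
where $\mathbf 1=(1,\dots,1)^T$.

If $\Phi=0$, then $\delta=0$. The final values obtained from $x_a=1$, $x_{a^\pm}=t$ would then be independent of $t$. But the first mutation produces a value at least $2t$, and by Lemma 2.2 values never decrease when $t\geq 1$. This contradiction proves (3.2).

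By (2.2) and (3.1), $B'|_I=B|_I$. Define new weights
$$m_v'=\sum_wm_w|(c_v)_w|\ge T.$$
The upper bound in (S2) for $B'$ follows at once from (2.2).

Let $i\in I$, so that $m'_i=m_i$. For $a\in Y$, the entry $b'_{ia}=\sum_bb_{ib}(c_a)_b$ has the sign of $c_a$, and $|b'_{ia}|\ge m_i+m_a'$. For $o\in O$, (3.2) gives $\sum_a\phi_a\ge m_o+2$. Hence
$$b'_{io}=b_{io}+\sum_ab_{ia}\phi_a\ \ge\ -\tfrac12m_im_o+m_i(m_o+2)+\sum_am_a\phi_a\ \ge\ m_i+m_o'.$$
Thus (S1) and (S2) hold for $I$ in $B'$. ∎

*Proof of Theorem 3.2.* We use induction on $|V|$, and then on the length of the sequence. Let $B'$ be the quiver after the maximal initial segment lying in $Y$. Its subquivers on $Y$, $I$, $O$ are heavy. Its remaining entries are at least $2T$ in absolute value, by Lemma 3.3. So $B'$ is heavy.

Suppose that the sequence continues, say with a vertex of $I$. We claim that $B|_{Y\cup O}$ is totally heavy. This is clear if $O=\emptyset$. Otherwise both $Y$ and $O$ are strong in this heavy quiver. It has fewer vertices than $B$, so both are exits by induction, and the claim follows.

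Consequently $B'|_{Y\cup O}$ is totally heavy. This is the subquiver on the complement of the strong subset $I$ of $B'$. Since $B'|_I=B|_I$ is also totally heavy, the induction on length applies to the rest of the sequence. ∎

### 3.2. Complete multipartite quivers

A quiver is *complete multipartite* if nonadjacency is an equivalence relation. We call the equivalence classes simply *classes*. An *obstruction* is one of the following configurations, together with its specified *apex*.

- An oriented triangle $v\to k\to w\to v$ with $2b_{wv}>b_{vk}b_{kw}$. Its apex is $k$.
- An oriented square $v\to k\to w\to k'\to v$ with $b_{kk'}=0$. Its apex is $\{k,k'\}$.

A vertex *splits* an obstruction if it separates two of its vertices.

**Theorem 3.4.** *Let $B$ be heavy and complete multipartite, and let $Y$ be a class. Suppose that no obstruction has its apex in $Y$, and that every vertex of $Y$ splits every obstruction. Then $Y$ is an exit.*

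*Proof.* In a reduced sequence, the maximal initial segment in $Y$ consists of distinct vertices. So let $\emptyset\ne K\subset Y$ and $B'=\mu_K(B)$. By induction on length, it suffices to show that $B'$ is heavy and complete multipartite, and that each class of $B'$ other than $Y$ satisfies the hypothesis.

For $v\notin Y$, call $\#\{k\in K: v\to k\text{ in }B\}$ the *height* of $v$. No square has its apex in $Y$, so all vertices of $Y$ separating a given pair do so in the same direction. Hence vertices of equal height are not separated by $K$, and their mutual entry is unchanged.

If $v$ is higher than $w$, then $v\to k\to w$ for some $k\in K$. No triangle has its apex in $Y$, so for each such $k$,
$$b'_{vw}\ge\tfrac12b_{vk}b_{kw}\ge T.\tag{3.3}$$
Thus $B'$ is heavy and complete multipartite, and $Y$ is one of its classes.

Consider an obstruction in $B'$, and suppose that it avoids $K$. Height does not increase along an arrow between vertices outside $Y$. Nor does it increase along a path $v\to k'\to w$ with $k'\in Y\setminus K$. So height is constant on the vertices of the obstruction outside $Y$. The configuration is then an obstruction in $B$ that no vertex of $K$ splits, contrary to the hypothesis.

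The obstruction therefore contains a path $w\to k\to v$ of $B'$ with $k\in K$. If it is a triangle, (3.3) shows that neither $v$ nor $w$ can be its apex. If it is a square, (3.3) shows that $v$ and $w$ are adjacent. In both cases its apex lies in $Y$.

Finally, let $j\notin Y$. If $j\to k$ in $B$, then $k\to j\to w$ in $B'$. Otherwise $v\to j\to k$ in $B'$. So $j$ splits the obstruction. ∎

The hypothesis of Theorem 3.4, like Definition 3.1, passes to every subquiver that meets $Y$.

## 4. Quivers associated with a finitely presented group

### 4.1. Pairs of reflections

Let $\Gamma=\langle g_1,\dots,g_n\mid\mathsf r_1,\dots,\mathsf r_p\rangle$ be an infinite finitely presented group, and put $d=2n+1$. Equip $\mathbb Z^d$ with the symmetric form $(e_a,e_a)=2$, $(e_a,e_b)=-2$ for $a\ne b$. All its values are even. If $(\alpha,\alpha)=2$, put $\tau_\alpha(\xi)=\xi-(\alpha,\xi)\alpha$. We write $\tau_a=\tau_{e_a}$, and $|\cdot|$ denotes the Euclidean norm.

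By Tits' theorem [Hu, Section 5.13], the group $W=\langle\tau_1,\dots,\tau_d\rangle$ is a free product of groups of order two. Moreover, $\xi_0=-\sum_ae_a$ has trivial stabilizer in $W$, because $(e_a,\xi_0)=2d-4>0$ for all $a$.

For a word $\mathsf w$ in the $g_i$, define $\psi(\mathsf w)\in W$ by $g_i\mapsto\tau_{2i-1}\tau_{2i}$. Put $\gamma_{\mathsf w}=[\psi(\mathsf w),\tau_d]$.

Let $\mathsf r_0$ be the empty word. The elements of $\Sigma=\{1,\dots,d\}\times\{0,\dots,p\}$ are called *letters*. For $s=(a,j)$ put $\alpha_s=e_a$ and $\beta_s=\psi(\mathsf r_j)e_a$. The letter $s$ acts on pairs of vectors by
$$(\xi,\eta)\mapsto(\tau_{\alpha_s}\xi,\ \tau_{\beta_s}\eta).$$

**Lemma 4.1** (cf. [Mih]). *We have $\mathsf w=1$ in $\Gamma$ if and only if some product of letters sends $(\xi_0,\gamma_{\mathsf w}\xi_0)$ to a pair with equal components.*

*Proof.* Let $H\subset W$ be the normal closure of the commutators $[\psi(\mathsf r_j),\tau_a]$. The letters generate the same subgroup of $W\times W$ as the diagonal together with the elements $(1,[\psi(\mathsf r_j),\tau_a])$. This subgroup is $\{(g,g'):g'^{-1}g\in H\}$. Since $\xi_0$ has trivial stabilizer, the condition of the lemma says that $\gamma_{\mathsf w}\in H$.

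If $\mathsf w=1$, then $\psi(\mathsf w)$ is central modulo $H$, so $\gamma_{\mathsf w}\in H$.

Now let $\mathsf w\ne1$. Every permutation of a set is a product of two permutations of order at most two. So we can let $W$ act on the set $\Gamma$ in such a way that $\tau_{2i-1}\tau_{2i}$ is left translation by $g_i$. Let $\tau_d$ be the transposition of $1$ and an element different from $1$ and $\mathsf w$. Then $H$ acts trivially and $\gamma_{\mathsf w}$ does not. ∎

### 4.2. Blocks

A *cell* is an ordered pair of elements. Its *cell vector* takes the values $1,-1$ on them and $0$ elsewhere.

Let $J$ be the disjoint union of four sets $J_{\epsilon\sigma}$ $(\epsilon,\sigma=\pm)$, each consisting of four cells and one extra element. Let $J_*$ be the disjoint union of two sets $J_{*\epsilon}$, each consisting of $d+1$ cells and one extra element. These six sets are the *parts*. We write $\epsilon_k$, and on $J$ also $\sigma_k$, for the signs labeling the part that contains $k$.

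Choose positive integers $\rho_k$ $(k\in J\sqcup J_*)$, constant on each cell, such that

(i) $\sum\rho_k^2$ has the same value $G/2$ on all six parts;

(ii) $q(K):=\sum_{k\in K}\epsilon_k\rho_k^2$ is nonzero for every subset $K$ of $J$ or of $J_*$ that is not a union of parts.

Such a choice exists. The real solutions of (i) with $G/2=1$ form a product of ellipsoids. Each ellipsoid has a rational point, so rational points are dense. Because of the extra elements, each $q(K)$ in (ii) is nonconstant on this product, so its zero set is nowhere dense. Choose a positive rational point off these zero sets and clear denominators. Every positive integer multiple of $\rho$ works equally well.

We define five vectors on $J$.

- The vector $\varphi_0$ is given by $\varphi_0(k)=\sigma_k\rho_k$.
- For $c=1,2,3$, the vector $\varphi_c$ is the sum of the $c$th cell vectors of $J_{++}$ and $J_{-+}$.
- The vector $\lambda$ is $\rho$ plus $1,8,4,7$ times the fourth cell vectors of $J_{++},J_{+-},J_{-+},J_{--}$, respectively.

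On $J_*$, put $\lambda=\rho+1$ on $J_{*+}$ and $\lambda=\rho$ on $J_{*-}$. Let $\iota:\mathbb Z^d\to\mathbb Z^{J_*}$ send $e_a$ to the $a$th cell vector of $J_{*+}$. Let $\chi$ be the last cell vector of $J_{*+}$. Finally, put
$$Q(K)=\sum_{k\in K}\epsilon_k\lambda_k^2 .$$

Replace $\rho$ by a sufficiently large multiple. We may then assume that $\rho_k>8$ for all $k$, and that every $\tau_{\alpha_s}$ and $\tau_{\beta_s}$ has Euclidean operator norm at most $G-1$. We also have the following.

**Lemma 4.2.** (a) *On each of the four subsets $\{\epsilon=\pm\}$, $\{\epsilon\sigma=\pm\}$ of $J$, the vectors $\lambda,\varphi_0,\dots,\varphi_3$ are orthogonal, with $|\varphi_0|^2=G$ and $|\varphi_c|^2=2$ for $c\ge1$. On both subsets $\{\epsilon=\pm\}$ we have $|\lambda|^2=G+130$.*

(b) *If $q(K)\ne0$, then $Q(K)$ and $\sum_{k\in K}\epsilon_k\lambda_k\rho_k$ have the sign of $q(K)$. For $K\subset J$, so does $\sum_{k\in K}\epsilon_k\lambda_k(\rho_k+\varphi_1(k))$.*

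(c) *$Q(K)\ne0$ for every nonempty $K\subsetneq J$ and every nonempty $K\subset J_*$. For $K\subset J_*$ nonempty, $\sum_{k\in K}\epsilon_k\lambda_k\rho_k$ has the sign of $Q(K)$.*

*Proof.* Part (a) is immediate, using $1^2+8^2=4^2+7^2$. In (b), $q(K)$ is quadratic in the multiple of $\rho$, and the corrections are at most linear.

For (c), it remains to consider $q(K)=0$. If $K\subsetneq J$, then $K$ consists of two parts with opposite $\epsilon$. So $Q(K)=2(i^2-j^2)\ne0$ for some $i\in\{1,8\}$ and $j\in\{4,7\}$. Otherwise $K=J_*$, and both sums are positive. ∎

### 4.3. The quivers

Let $R$ be a quiver with at least one arrow, and let $F_1$ be its vertex set. For each pair $i\to j$ in $R$, joined by $r_{ij}$ arrows, introduce a vertex $f_{ij}$. Draw $r_{ij}$ arrows $i\to f_{ij}$ and one arrow $f_{ij}\to j$. Let $F_2$ be the set of new vertices, and let $R^\sharp=(b^\sharp_{ff'})$ be the bipartite quiver on $F=F_1\sqcup F_2$ formed by these arrows. Then
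$$\mu_{F_2}(R^\sharp)|_{F_1}=R.\tag{4.1}$$

For each $s\in\Sigma$ let $Z_s$ be a copy of $J$, and let $Z_*=J_*$. We call these sets *blocks*, and write $S$ for their union. The two subsets $\{\epsilon=\pm\}$ of a block are its *halves*. Our vertex set is $V=S\sqcup F$. Fix a linear order on $\Sigma\cup\{*\}$.

Let $\Lambda$ be a large integer. From now on, constants implied by $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $\Gamma$, $R$ and $\rho$. We take $\Lambda$ sufficiently large in terms of these data and $T$.

For $k\in Z_s$ and $j\in Z_t$, with distinct $s,t\in\Sigma$, put
$$\begin{aligned}M_{kj}={}&\Lambda\lambda_k\lambda_j+\varphi_0(k)\varphi_0(j)+\tfrac G2\varphi_1(k)\varphi_1(j)\\&-\tfrac12(\alpha_s,\alpha_t)\varphi_2(k)\varphi_2(j)-\tfrac12(\beta_s,\beta_t)\varphi_3(k)\varphi_3(j).\end{aligned}$$
For $k\in Z_s$, $s\in\Sigma$, and $j\in Z_*$, put
$$M_{kj}=M_{jk}=\Lambda\lambda_k\lambda_j+\bigl(\varphi_0(k)-G\varphi_1(k)\bigr)\epsilon_j\rho_j-\varphi_2(k)\iota(\alpha_s)_j+\varphi_3(k)\iota(\beta_s)_j.$$
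These are positive integers of the form $\Lambda\lambda_k\lambda_j+O(1)$.

A *configuration* $\omega=(\theta,u,\xi,\eta)$ consists of signs $\theta_t$ and integers $u_t$ for $t\in\Sigma\cup\{*\}$, together with $\xi,\eta\in\mathbb Z^d$. Its quiver $B_\omega$ has no arrows inside any block, inside $F_1$, or inside $F_2$. The other entries are as follows, where $[f\in F_2]$ is 1 or 0 according as $f\in F_2$ or not.

- For $k\in Z_s$ and $j\in Z_t$ with $s<t$,
$$b_{kj}=\theta_s\theta_t\epsilon_k\epsilon_jM_{kj}.$$
- For $f\in F$ and $k\in Z_s$ with $s\in\Sigma$,
$$b_{fk}=u_s\bigl(\varphi_0(k)+[f\in F_2]\varphi_1(k)\bigr)+(\alpha_s,\xi)\varphi_2(k)+(\beta_s,\eta)\varphi_3(k).$$
- For $f\in F$ and $k\in Z_*$, with the upper sign for $F_1$ and the lower sign for $F_2$,
$$b_{fk}=\pm u_*\epsilon_k\rho_k+h_k,\qquad h=2\iota(\xi-\eta)+\Lambda^2\chi.$$
- For $f\in F_1$ and $f'\in F_2$,
$$b_{ff'}=b^\sharp_{ff'}+2\Lambda^4.$$

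The vectors $\xi,\eta$ carry the computation in $W\times W$. The much larger integers $u_t$ keep the signs under control. The block $Z_*$ tests whether $\xi=\eta$.

A letter $s\in\Sigma$ acts on configurations as an involution. It changes the signs of $\theta_s$ and $u_s$, replaces $u_t$ by $u_t+Gu_s$ for all $t\ne s$ (including $t=*$), and acts on $(\xi,\eta)$ as in Section 4.1.

For a word $\mathsf w$, define $\omega_{\mathsf w}$ by
$$\theta_t=1,\qquad\xi=\Lambda^2\xi_0,\qquad\eta=\Lambda^2\gamma_{\mathsf w}\xi_0,\qquad u_t=\lceil\Lambda(|\xi|+|\eta|)\rceil .$$
Put $B_{\mathsf w}=B_{\omega_{\mathsf w}}$. From now on, $\omega$ lies in the orbit of $\omega_{\mathsf w}$ under the letters, and $U=u_*$.

**Lemma 4.3.** *We have $U\ge\Lambda^3$, $|u_t|\asymp U$ for all $t$, and $|\xi|+|\eta|\le U/\Lambda$.*

*Proof.* Reach $\omega$ by a product of letters with no two consecutive letters equal. Let $m$ be the smallest positive coordinate of $u$. We claim that the coordinate of the last letter lies in $[-m,-m/(G+2)]$, and that all other coordinates lie in $[m,2m]$.

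Initially all coordinates equal $m$. Applying a new letter $s$ puts every $u_t$ with $t\ne s$ in $[(G-1)u_s,(G+2)u_s]$. Since $G\ge4$, the claim persists. Moreover, $m$ is multiplied by at least $G-1$, while $|\xi|$ and $|\eta|$ are multiplied by at most $G-1$. The lemma follows. ∎

Consequently $|b_{fk}|\asymp U$ for all $f\in F$ and $k\in S$. For $s\in\Sigma$, the sign of $b_{fk}$ on $Z_s$ is $\sigma_k\operatorname{sgn}u_s$. On $Z_*$ it is $\epsilon_k$ for $f\in F_1$ and $-\epsilon_k$ for $f\in F_2$. Also $h=O(U/\Lambda)$. The values of $U$ for $\omega$ and $s\omega$ are comparable, since $|u_s|$ is the same for both.

### 4.4. Mutations in a block

Fix a block $Z=Z_s$, with $s\in\Sigma\cup\{*\}$. Split $S\setminus Z$ into two *sides* $S_+$ and $S_-$ by the rule
$$j\in S_\kappa\iff\operatorname{sgn}b_{kj}=\kappa\epsilon_k\ \text{ for all }k\in Z.$$
Each other block has one half on each side.

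Let $K\subset Z$, and let $\Delta$ denote the change of an entry of $B_\omega$ under $\mu_K$. Entries inside one side, inside $F_1$, and inside $F_2$ are unchanged. The mutation rule gives
$$\Delta b_{ij}=\sum_{k\in K}\epsilon_kM_{ki}M_{kj}\qquad(i\in S_-,\ j\in S_+),\tag{4.2}$$
$$\Delta b_{fj}=\sum_{k\in K,\ \operatorname{sgn}b_{fk}=\kappa\epsilon_k}b_{fk}M_{kj}\qquad(f\in F,\ j\in S_\kappa).\tag{4.3}$$
For $f\in F_1$ and $f'\in F_2$, we have $\Delta b_{ff'}=0$ if $s\in\Sigma$, because no vertex of $Z$ separates them. If $s=*$, then
$$\Delta b_{ff'}=\sum_{k\in K}\epsilon_k\bigl(U^2\rho_k^2-h_k^2\bigr).\tag{4.4}$$

**Proposition 4.4.** (a) *For $s\in\Sigma$, we have $\mu_{Z_s}(B_\omega)=B_{s\omega}$.*

(b) *In $\mu_{Z_*}(B_\omega)$, the entry $(f,f')\in F_1\times F_2$ equals $b^\sharp_{ff'}-8|\xi-\eta|^2$.*

*Proof.* (a) For fixed $j$, the vector $k\mapsto M_{kj}$ lies in the span of $\lambda,\varphi_0,\dots,\varphi_3$. By Lemma 4.2(a), these vectors have the same Gram matrix on the two halves of $Z_s$. So (4.2) vanishes.

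The sum (4.3) runs over the set $\{\epsilon\sigma=\kappa\operatorname{sgn}u_s\}$. By Lemma 4.2(a), for $j\in Z_t$ with $t\in\Sigma$, it equals
$$Gu_s\bigl(\varphi_0(j)+[f\in F_2]\varphi_1(j)\bigr)-(\alpha_s,\alpha_t)(\alpha_s,\xi)\varphi_2(j)-(\beta_s,\beta_t)(\beta_s,\eta)\varphi_3(j).$$
For $j\in Z_*$ it equals
$$\pm Gu_s\epsilon_j\rho_j-2(\alpha_s,\xi)\iota(\alpha_s)_j+2(\beta_s,\eta)\iota(\beta_s)_j,$$
with the upper sign for $F_1$. These are exactly the changes caused by $\omega\mapsto s\omega$. The rows of $Z_s$ change sign on both sides of the asserted equality.

(b) We have $q(J_*)=0$, and $h$ is supported on $J_{*+}$. So (4.4) equals $-|h|^2=-8|\xi-\eta|^2-2\Lambda^4$. ∎

## 5. Undecidability

### 5.1. Main theorem

We can now state the main theorem.

**Theorem 5.1.** *Let $R$ be a quiver with at least one arrow, let $T\ge2$, and let $\Gamma$ be an infinite finitely presented group. The connected quivers $B_{\mathsf w}$ have a common vertex set, are computable from $\mathsf w$, and satisfy the following.*

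(a) *If $\mathsf w=1$ in $\Gamma$, then $R$ is a subquiver of a quiver in the mutation class of $B_{\mathsf w}$.*

(b) *If $\mathsf w\ne1$ in $\Gamma$, then every nonzero entry of every quiver in that mutation class has absolute value at least $T$.*

**Corollary 5.2.** *Each of the following properties of a quiver $B$ is undecidable, even among connected quivers with a suitable fixed number of vertices.*

1. *The mutation class of $B$ contains $R$ as a subquiver, for any fixed $R$ with at least one arrow.*
2. *The mutation class contains a quiver with exactly $k$ arrows between some two vertices, for any fixed $k\ge1$.*
3. *The seed $(B,x,y)$ has a period whose dilogarithm identity is nontrivial.*
4. *The seed has a nonempty reduced period.*
5. *We have $N_+=N_-$ for every period of the seed.*
6. *The exchange graph is bipartite.*

*Proof.* Take $\Gamma$ with unsolvable word problem [No, Bo]. Such a group is infinite. For (1), apply Theorem 5.1 with $T$ larger than all multiplicities in $R$. Item (2) is the case where $R$ has two vertices. Items (3)–(6) follow from (2) with $k=1$ and Theorem 2.3. ∎

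In particular, in a suitable fixed rank, no computable function of $B$ bounds the length of the shortest period with a nontrivial identity, when one exists.

### 5.2. Proof of Theorem 5.1

Suppose that $\mathsf w=1$. By Lemma 4.1 and Proposition 4.4(a), block mutations lead to a quiver $B_\omega$ with $\xi=\eta$. Mutating $Z_*$ then produces $R^\sharp$ on $F$, by Proposition 4.4(b). Now (4.1) proves (a).

For (b), assume that $\mathsf w\ne1$. Then $|\xi-\eta|\ge\Lambda^2$ throughout the orbit, by Lemma 4.1.

A *partial quiver* is a quiver $\mu_K(B_\omega)$ with $\emptyset\ne K\subset Z=Z_s$, where $K\ne Z$ unless $s=*$. Let $\mathcal F$ consist of all $B_\omega$ and all partial quivers. The *active* vertices of $B_\omega$ are those of $S$, and the active vertices of a partial quiver are those of $Z$. By Proposition 4.4(a), mutation at an active vertex keeps us in $\mathcal F$. We show that the remaining vertices lead to exits.

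*Step 1: Sizes of the entries.* Consider a partial quiver. For $s\in\Sigma$, put
$$K_\kappa=\{k\in K:\epsilon_k\sigma_k=\kappa\operatorname{sgn}u_s\},\qquad\text{so that}\qquad q(K)=q(K_+)+q(K_-).$$
We call the following pairs of vertices *raised*.

- **(R1)** All pairs $i\in S_-$, $j\in S_+$. By (4.2), $b_{ij}=\Lambda^2\lambda_i\lambda_jQ(K)+O(\Lambda)$. So $|b_{ij}|\asymp\Lambda^2$, and $b_{ij}$ has the sign of $Q(K)$.
- **(R2)** If $s\in\Sigma$ and $q(K_\kappa)\ne0$, all pairs $f\in F$, $j\in S_\kappa$. By (4.3) and Lemma 4.2(b), $|b_{fj}|\asymp\Lambda U$, with sign $\kappa\operatorname{sgn}q(K_\kappa)$.
- **(R3)** If $s=*$, all pairs in $F_1\times S_+$ and in $S_-\times F_2$. By (4.3) and Lemma 4.2(c), these entries have size $\asymp\Lambda U$ and the sign of $Q(K)$.
- **(R4)** If $s=*$ and $K\ne Z_*$, all pairs in $F_1\times F_2$. Here $q(K)\neq0$. By (4.4), these entries have size $\asymp U^2$ and the sign of $q(K)$, which is that of $Q(K)$.

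For (R2), we used that (4.3) equals
$$\kappa\Lambda|u_s|\lambda_j\sum_{k\in K_\kappa}\epsilon_k\lambda_k\bigl(\rho_k+[f\in F_2]\varphi_1(k)\bigr)+O(U).$$

If $s\in\Sigma$ and $q(K_\kappa)=0$, condition (ii) shows that $K_\kappa$ is empty or is the whole set $\{\epsilon\sigma=\kappa\operatorname{sgn}u_s\}$. The entries between $F$ and $S_\kappa$ are then exactly those of $B_\omega$ or of $B_{s\omega}$.

Thus each entry of a pair that is not raised agrees up to sign with an entry of $B_\omega$ or $B_{s\omega}$, or is given by Proposition 4.4(b). The nonzero entries have the following sizes.

| Pair | Not raised | Raised |
|---|---|---|
| $S$, $S$ | $\asymp\Lambda$ | $\asymp\Lambda^2$ |
| $F$, $S$ | $\asymp U$ | $\asymp\Lambda U$ |
| $F_1$, $F_2$ | $\gtrsim\Lambda^4$ and $\lesssim U^2/\Lambda^2$ | $\asymp U^2$ |

The entries on $F_1\times F_2$ differ from each other by $O(1)$. In $B_\omega$ itself, no pair is raised.

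Every member of $\mathcal F$ is therefore heavy and complete multipartite. The classes of $B_\omega$ are the blocks, $F_1$ and $F_2$. The classes of a partial quiver are $Z$, the halves of the other blocks, $F_1$ and $F_2$.

*Step 2: An inequality.* We claim that, whenever $a$ is adjacent to both $v$ and $w$,
$$|b_{vw}|\lesssim\Lambda^{-1}|b_{va}b_{aw}|,\tag{5.1}$$
unless $a\in Z$ and the pair $v,w$ is raised.

If $a\in F$, or if the pair is not raised, this follows from the table and $U\ge\Lambda^3$. Suppose that $a\in S\setminus Z$ and that the pair is raised. The list (R1)–(R4) shows that one of the pairs $v,a$ and $a,w$ is raised too. The table again gives (5.1).

*Step 3: Strong classes.* Let $Y$ be an inactive class such that the entries $b_{va}$, $a\in Y$, have a constant sign for each $v\notin Y$. Put
$$m_a=\sqrt\Lambda\quad(a\in Y),\qquad m_v=\tfrac12\min_{a\in Y}|b_{va}|\quad(v\notin Y).$$
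By Step 1, $|b_{va}|\asymp m_v\gtrsim\Lambda$ for all $a\in Y$. Together with (5.1), this gives (S2) for large $\Lambda$. So $Y$ is strong.

This applies to $F_1$ and $F_2$ in every member of $\mathcal F$. It also applies to all inactive classes of a partial quiver with $s\in\Sigma$ and $q(K_+)q(K_-)\ne0$, because then all pairs between $F$ and $S\setminus Z$ are raised.

*Step 4: The remaining classes.* Consider a partial quiver with $s=*$, or with $s\in\Sigma$ and $q(K_+)q(K_-)=0$. We show that every obstruction has its apex in $Z$ and is split by every $j\in S\setminus Z$. The halves of the other blocks then satisfy the hypothesis of Theorem 3.4.

First consider a square with apex $\{k,k'\}$. Its other two vertices separate $k$ and $k'$ in opposite directions. No vertex separates two elements of $F_1$ or two elements of $F_2$, so $k,k'$ lie in one block $Z_t$.

Suppose that no vertex of $S$ separates them. Then both other vertices lie in $F$. If $t\in\Sigma$, all vertices of $F$ that separate $k,k'$ do so in the same direction, by Step 1 and the signs listed after Lemma 4.3. If $t=*$, no vertex of $F$ separates them. Either way we have a contradiction.

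So some vertex of $S$ separates $k$ and $k'$. This is impossible within a half of a block other than $Z$. Hence $k,k'\in Z$, and then every $j\in S\setminus Z$ separates them.

Next consider a triangle. By (5.1), its apex $k$ lies in $Z$ and its other two vertices form a raised pair. We extend the two sides to a partition $V\setminus Z=V_-\sqcup V_+$ with $S_\pm\subset V_\pm$, as follows.

- If $s=*$, put $F_1$ in $V_-$ and $F_2$ in $V_+$.
- If $s\in\Sigma$ and $q(K_\kappa)\ne0$ for one sign $\kappa$, put $F$ in $V_{-\kappa}$. In this case $q(K)=q(K_\kappa)$ has the sign of $Q(K)$.
- Otherwise no raised pair meets $F$, and we put $F$ in $V_-$.

By Step 1, every raised pair consists of some $v\in V_-$ and $w\in V_+$, and $b_{vw}$ has the sign of $Q(K)$. Moreover, $v$ then forms a raised pair with every vertex of $S_+$, and $w$ with every vertex of $S_-$.

Assume $Q(K)>0$; the other case follows by reversing the arrows in the argument. The triangle is $v\to w\to k\to v$. We claim that $k$ points to all of $S_-$ and that all of $S_+$ points to $k$. This is clear if $v\in S_-$ or $w\in S_+$. Otherwise $s=*$ and $v\in F_1$, and $v$ has the same signs on $Z_*$ as the vertices of $S_-$.

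It follows that $k\to j\to w$ for $j\in S_-$, and $v\to j\to k$ for $j\in S_+$. So every $j\in S\setminus Z$ splits the triangle.

*Step 5: Induction.* We prove by induction on $|V'|$ that $B|_{V'}$ is totally heavy for all $B\in\mathcal F$ and all $V'\subset V$.

Fix $V'$. We use a second induction, for all $B\in\mathcal F$ at once, on the length of a reduced sequence $\mathbf k$ for $B|_{V'}$. The empty sequence is covered by Step 1. If the first vertex is active, mutating it gives the restriction of another member of $\mathcal F$, and the second induction applies.

Otherwise the first vertex lies in an inactive class $Y$. By Steps 3 and 4, either $Y\cap V'$ is strong in $B|_{V'}$, or it satisfies the hypothesis of Theorem 3.4. In the second case it is an exit.

In the first case, the subquiver on $Y\cap V'$ has no arrows. The sets $I\cap V'$ and $O\cap V'$ are proper subsets of $V'$, so their subquivers are totally heavy by the first induction. Hence $Y\cap V'$ is an exit by Theorem 3.2.

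In both cases $\mu_{\mathbf k}(B|_{V'})$ is heavy. Taking $V'=V$ and $B=B_{\mathsf w}$ proves (b). ∎

### 5.3. Concluding remark

The quivers $B_{\mathsf w}$ have nonadjacent vertices, so their exchange graphs always contain squares. Theorem 5.1 therefore says nothing about the existence of periods when commutations are counted. We leave this question open.

**Problem 5.3.** Is it decidable whether the exchange graph of a given quiver is a tree?
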